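\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\epsilon}
\newcommand{\dn}{\Delta_{n-1}}

\title{Coboundary Expansion and Mixing of Product Cayley Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a subset $A$ of a finite group $G$ of order $n$, the \emph{balanced Cayley complex} $Y_{A,k}$ consists of the $(k-1)$-skeleton of the complete $(k+1)$-partite complex on $k+1$ copies of $G$, and of the $k$-simplices $(x_0,\ldots,x_k)$ with $x_0\cdots x_k\in A$. We prove that if $A$ is a product of $k$ sets with small nontrivial Fourier coefficients, then $Y_{A,k}$ reproduces the normalized size of every coboundary of the complete complex up to a factor $1\pm\eps$, over all abelian coefficient groups. It also satisfies an expander mixing lemma for arbitrary sets of $(k-1)$-faces.

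This gives an Alon--Roichman theorem for coboundary expansion over every finite group, with degree $O(\log^k n)$, and the exponent $k$ is optimal. The same method turns any expander graph into an explicit coboundary expander with a complete skeleton and bounded degree. It also shows that the smallest arithmetic expanders for lines in $\F_p^\ell$ have size $\Theta(\ell^{p-1})$, matching a lower bound of Bri\"et and Rao, whose upper bound was exponential in $\ell$.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group of order $n$, and let $Y_{G,k}$ be the join of $k+1$ copies of the discrete set $G$. Its $k$-simplices are the tuples $x=(x_0,\ldots,x_k)\in G^{k+1}$. For $A\subset G$, the \emph{balanced Cayley complex} $Y_{A,k}$ is obtained from $Y_{G,k}$ by deleting the $k$-simplices with $x_0\cdots x_k\notin A$. Each $(k-1)$-simplex of $Y_{A,k}$ has \emph{degree} $|A|$, that is, it lies in $|A|$ simplices of dimension $k$.

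For abelian $G$ there is also a non-partite version, the \emph{sum complex} $X_{A,k}$ of \cite{LMR}. It is obtained from the $k$-skeleton of the simplex $\dn$ on $G$ by deleting the $k$-simplices whose vertex sum is not in $A$. Both constructions extend Cayley graphs to higher dimensions.

Alon and Roichman \cite{AR} showed that $O(\log n)$ random generators give an expanding Cayley graph. The spectral form of their theorem holds in every dimension. Write $\mu_{k-1}$ for the least eigenvalue of the reduced $(k-1)$-Laplacian.

\begin{theorem}[\cite{BM,M}]\label{t:old}
Fix $k$ and $\eps>0$, and let $A$ be a random subset of $G$ of size $m=\lceil Ck^2\eps^{-2}\log n\rceil$, with $C$ a large absolute constant. With probability $1-O(1/n)$ we have $\mu_{k-1}(Y_{A,k})\ge(1-\eps)m$, and for abelian $G$ also $\mu_{k-1}(X_{A,k})\ge(1-\eps)m$.
\end{theorem}

For graphs, a spectral gap gives both edge expansion and the expander mixing lemma. In higher dimensions it gives neither, and we are concerned here with these two combinatorial properties.

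Let $M$ be an abelian group and $\phi\in C^{k-1}(X;M)$. We write $\|d\phi\|_X$ for the number of $k$-simplices of $X$ on which $d\phi\neq0$, and $\|[\phi]\|$ for the least support size of a cochain in $\phi+B^{k-1}(X;M)$. The \emph{coboundary expansion} of $X$ is
\[
h_{k-1}(X;M)=\inf\left\{\frac{\|d\phi\|_X}{\|[\phi]\|}:\phi\notin B^{k-1}(X;M)\right\}.
\]

\noindent{\bf Example:} Let $G=\F_2^\ell$ and let $q$ be a nonzero quadratic form. Then
\[
q(x+y+z)=\big(q(x+y)+q(x)\big)+\big(q(y+z)+q(y)\big)+\big(q(z+x)+q(z)\big),
\]
so $q(x+y+z)$ is a nonzero coboundary on $Y_{G,2}$. If $|A|<\binom{\ell+1}{2}$, then $q$ can be chosen to vanish on $A$. Hence for large $\ell$ the complexes $Y_{A,2}$ of Theorem \ref{t:old} have $h_1(Y_{A,2};\F_2)=0$, although their spectral gap is nearly optimal.

\medskip
We show that a product of $k$ expanding sets has no obstruction of this or any other kind. For a probability measure $\alpha$ on $G$ let
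\[
\lambda(\alpha)=\max_\rho\Big\|\sum_{a\in G}\alpha(a)\rho(a)\Big\|,
\]
where $\rho$ runs over the nontrivial irreducible unitary representations. For a set or multiset $A$, the quantity $\lambda(A)$ refers to the uniform measure on $A$. The notation $a=(1\pm\eps)b$ means $|a-b|\le\eps b$.

\begin{theorem}\label{t:main}
Let $k\ge1$ and $0<\eps<1$. Let $A_1,\ldots,A_k$ be subsets of a finite group $G$ with $\lambda(A_i)\le(\eps/36)^{2^{k-1}}$, and suppose that $A=A_1\cdots A_k$ has $m=|A_1|\cdots|A_k|$ elements.
\begin{enumerate}
\item[(i)] For every abelian group $M$ and every $\phi\in C^{k-1}(Y_{G,k};M)$,
\[
\|d\phi\|_{Y_{A,k}}=(1\pm\eps)\frac mn\,\|d\phi\|_{Y_{G,k}}.
\]
In particular $h_{k-1}(Y_{A,k};M)=(1\pm\eps)\frac mn h_{k-1}(Y_{G,k};M)$, which is at least $\frac{(1-\eps)m}{2^{k+1}-1}$.
\item[(ii)] Let $\mathcal F$ be any set of $(k-1)$-simplices, and let $N_A(\mathcal F)$ count the $k$-simplices of $Y_{A,k}$ all of whose facets lie in $\mathcal F$. Then
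\[
\Big|N_A(\mathcal F)-\frac mn N_G(\mathcal F)\Big|\le\eps mn^k.
\]
\item[(iii)] If $G$ is abelian, then $\|d\phi\|_{X_{A,k}}=(1\pm\eps)\frac mn\|d\phi\|_{\dn}$ for all $M$ and all $\phi\in C^{k-1}(\dn;M)$. Moreover,
\[
h_{k-1}(X_{A,k};M)\ge\frac{(1-\eps)m}{k+1},\qquad \mu_{k-1}(X_{A,k})\ge(1-\eps)m.
\]
\item[(iv)] If $k=2$, then $Y_{A,2}$ is simply connected.
\end{enumerate}
\end{theorem}

Random factors give a combinatorial Alon--Roichman theorem in all dimensions, with the right order of magnitude.

\begin{theorem}\label{t:random}
Fix $k$ and $\eps$, and let $\lambda=(\eps/36)^{2^{k-1}}$.
\begin{enumerate}
\item[(i)] Let $G$ be any group of order $n$, and let each of $A_1,\ldots,A_k$ consist of $r=\lceil6\lambda^{-2}\log n\rceil$ independent uniform elements. With probability at least $1-(2k+r^{2k})/n$, the hypotheses of Theorem \ref{t:main} hold with $m=r^k=O(\log^kn)$.
\item[(ii)] If $G=\F_2^\ell$ and $A\subset G$ is any set with $h_{k-1}(Y_{A,k};\F_2)>0$, then $|A|\ge\sum_{i\le k}\binom\ell i$.
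\end{enumerate}
\end{theorem}

Bounded degree expanders give explicit complexes of bounded degree. Let $\Gamma$ be a $D$-regular graph on the vertex set $\Z_n$, and let $\lambda(\Gamma)$ be the second singular value of its normalized adjacency matrix. Define $X_{\Gamma,k}$ to be the $(k-1)$-skeleton of $\dn$, together with those $k$-simplices $\{x_0,\ldots,x_k\}$ for which there are neighbours $z_i$ of $x_i$ with $z_0+\cdots+z_k=0$. Every $(k-1)$-simplex of $X_{\Gamma,k}$ has degree at most $D^{k+1}$. Put
\[
c_k(\lambda)=(1-\lambda^2)^k\,2^{-k(k+4)}.
\]

\begin{theorem}\label{t:bounded}
Let $M$ be any abelian group and let $\lambda<1$.
\begin{enumerate}
\item[(i)] If $\lambda(\Gamma)\le\lambda$, then $h_{k-1}(X_{\Gamma,k};M)\ge c_k(\lambda)/(k+1)$.
\item[(ii)] If $S\subset G$ and $\lambda(S)\le\lambda$, then the product set $S^k$ satisfies $h_{k-1}(Y_{S^k,k};M)\ge c_k(\lambda)/(2^{k+1}-1)$.
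\item[(iii)] Let $p,q\equiv1\pmod4$ be primes with $\left(\frac pq\right)=1$, $p\ge p_0(k,\eps)$ and $q>p^k$. Let $A\subset PSL_2(\F_q)$ be the set of reduced words of length $k$ in the $p+1$ generators of Lubotzky, Phillips and Sarnak. Then $A$ satisfies conclusions (i) and (ii) of Theorem \ref{t:main}, with $m=(p+1)p^{k-1}$.
\end{enumerate}
\end{theorem}

The mixing property has an arithmetic consequence. Below, $\|f\|_s=(\E_{x\in G}|f(x)|^s)^{1/s}$.

\begin{theorem}\label{t:ap}
For all $k\ge1$ and $\eps>0$ there is a $\lambda>0$ with the following property. If $G$ is a finite abelian group and $B$ is the multiset $A_1+\cdots+A_k$, where $\lambda(A_i)\le\lambda$ for all $i$, then all functions $f_0,\ldots,f_k$ on $G$ satisfy
\[
\Big|\E_{a\in B}\E_{x\in G}\prod_{i=0}^kf_i(x+ia)-\E_{a\in G}\E_{x\in G}\prod_{i=0}^kf_i(x+ia)\Big|\le\eps\prod_{i=0}^k\|f_i\|_{k+1}.
\]
In particular, every $G$ has such a multiset $B$ of size $O_{k,\eps}(\log^k|G|)$.
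\end{theorem}

\noindent{\bf Remarks:}

\noindent 1. Beit-Aharon and Meshulam \cite{BM} asked for a non-abelian version of their spectral theorem. Meshulam \cite{M} proved one, and raised the corresponding questions for coboundary expansion, for random sets and for the generators of \cite{LPS}. Theorems \ref{t:random} and \ref{t:bounded} answer these questions for $k$-fold products of such sets. They do not treat sets of independent random elements, or the generators of \cite{LPS} themselves; see Section \ref{s:con}.

\smallskip
\noindent 2. Dotterrer and Kahle \cite{DK} asked for coboundary expanders whose $(k-1)$-simplices have bounded degree. Examples with a complete skeleton were found over $\F_2$ by Lubotzky and Meshulam \cite{LM} for $k=2$, and by Lubotzky, Luria and Rosenthal \cite{LLR} for all $k$. Both constructions are random, and the second uses Keevash's theorem on designs. We know of no earlier explicit construction with a complete skeleton. Coboundary expanders over $\F_2$ with bounded \emph{vertex} degrees are now known as well \cite{CL,O}. These have sparse skeleta, whereas our aim is to approximate the complete complex, cochain by cochain.

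\smallskip
\noindent 3. A multiset as in Theorem \ref{t:ap} is an \emph{arithmetic expander} in the sense of Bri\"et and Rao \cite{BR}. For $G=\F_p^\ell$ and $k=p-1$ they proved that, for small $\eps$, its size must be $\Omega_p(\ell^{p-1})$, and that size $p^{(1-1/p+o(1))\ell}$ is achievable. Theorem \ref{t:ap} shows that their lower bound is the truth. With the generating sets of \cite{JM}, the construction is deterministic. For later work on the related problem of independent random differences, see \cite{BC,D}.

\smallskip
\noindent 4. Our induction is modelled on Viola's proof \cite{V}, following \cite{BV,L}, that a sum of $k$ small-bias distributions fools polynomials of degree $k$. The idea of comparing with an independent uniform sample is his. We replace polynomials by arbitrary products of functions on facets, and dispense with commutativity. We also make the error \emph{relative} rather than additive, which is what controls cochains of small support. The lower bound in Theorem \ref{t:random}(ii) adapts the polynomial argument of \cite{BR}.

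\medskip
Section \ref{s:cyl} reduces the properties above to one inequality for products of unimodular functions. Section \ref{s:step} proves this inequality (Theorem \ref{t:sp}), one expander step at a time. Theorems \ref{t:main}--\ref{t:bounded} are deduced in Section \ref{s:proofs}, and Theorem \ref{t:ap} in Section \ref{s:ap}. Open problems are collected in Section \ref{s:con}.

\section{Cochains and Cylinder Products}\label{s:cyl}

Let $V$ be a set of size $n$, and let $\pi$ be the uniform measure on $V^{k+1}$. A \emph{cylinder product} on $V^{k+1}$ is a function $\Phi=\Phi_0\cdots\Phi_k$, where $\Phi_i$ takes values in the unit circle and does not depend on $x_i$. Its \emph{energy} with respect to a probability measure $\nu$ on $V^{k+1}$ is
\[
\En_\nu(\Phi)=\E_\nu|1-\Phi|^2.
\]
We call $\nu$
\begin{itemize}
\item an \emph{$\eps$-sparsifier} if $\En_\nu(\Phi)=(1\pm\eps)\En_\pi(\Phi)$ for all cylinder products $\Phi$;
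\item \emph{$c$-dominant} if $\En_\nu(\Phi)\ge c\,\En_\pi(\Phi)$ for all cylinder products $\Phi$;
\item \emph{balanced} if its marginal on any $k$ of the coordinates is uniform.
\end{itemize}
These properties are preserved when a permutation of $V$ is applied to one coordinate. For $k=0$ the cylinder products are constants, so every $\nu$ is a $1$-dominant $0$-sparsifier.

A $(k-1)$-cochain $\phi$ on the join of $k+1$ copies of $V$ is a tuple of functions $\phi_0,\ldots,\phi_k:V^{k+1}\to M$, with $\phi_i$ independent of $x_i$. Its coboundary is $d\phi=\sum_i(-1)^i\phi_i$.

A cochain $\phi\in C^{k-1}(\dn;M)$ may be viewed as an alternating function on $V^k$ that vanishes on tuples with a repeated entry. It then defines a cochain $\tilde\phi$ on the join, by $\tilde\phi_i(x)=\phi(x_0,\ldots,\widehat{x_i},\ldots,x_k)$. If $x_i=x_j$ with $i\ne j$, then the $i$-th and $j$-th terms of $d\tilde\phi(x)$ cancel and the others vanish. Therefore
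\begin{equation}\label{e:alt}
d\tilde\phi(x)=
\begin{cases}
\pm\, d\phi(\{x_0,\ldots,x_k\})&\text{if the $x_i$ are distinct},\\
0&\text{otherwise}.
\end{cases}
\end{equation}

The first two parts of the next claim are standard \cite{DK,G,MW}. We include the proofs because we need arbitrary coefficients.

\begin{claim}\label{c:basic}
Let $M$ be an abelian group.
\begin{enumerate}
\item[(i)] $h_{k-1}(Y_{G,k};M)\ge n/(2^{k+1}-1)$.
\item[(ii)] $h_{k-1}(\dn;M)\ge n/(k+1)$.
\item[(iii)] If $\nu$ is a balanced measure on $V^{k+1}$, then $\En_\nu(\Phi)\le4^{k+1}\En_\pi(\Phi)$ for every cylinder product $\Phi$.
\end{enumerate}
\end{claim}

\begin{proof}
For $x,z\in V^{k+1}$ and $S\subset\{0,\ldots,k\}$, let $x^S$ agree with $z$ on $S$ and with $x$ elsewhere. If a function $f$ does not depend on some coordinate, then $\sum_S(-1)^{|S|}f(x^S)=0$. Hence
\begin{equation}\label{e:oct}
d\phi(x)=\sum_{S\ne\emptyset}(-1)^{|S|+1}d\phi(x^S).
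\end{equation}

(i) Fix $z$. The $2^{k-i}$ terms of (\ref{e:oct}) with $\min S=i$ do not depend on $x_i$, so grouping the terms in this way defines a cochain $\psi$ with $d\psi=d\phi$. Since $Y_{G,k}$ is homotopy equivalent to a wedge of $k$-spheres, $\psi-\phi$ is a coboundary. For uniform $z$, the expected support size of $\psi$ is at most $\sum_i2^{k-i}n^k\,\pi(d\phi\ne0)=(2^{k+1}-1)\|d\phi\|_{Y_{G,k}}/n$.

(ii) For a vertex $v$ put $\phi_v(\tau)=\phi(v\tau)$. The cochain $\phi-d\phi_v$ equals $d\phi(v\sigma)$ on simplices $\sigma\not\ni v$, and vanishes on the others. Its support sizes, summed over $v$, add up to $(k+1)\|d\phi\|_{\dn}$.

(iii) Let $x\sim\nu$ and $z\sim\pi$ be independent. Since $\nu$ is balanced, $x^S$ is uniform for every $S\ne\emptyset$. The multiplicative form of (\ref{e:oct}) gives $|1-\Phi(x)|\le\sum_{S\ne\emptyset}|1-\Phi(x^S)|$. Now take $L^2$ norms.
\end{proof}

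\begin{proposition}\label{p:cons}
Let $\nu$ be an $\eps$-sparsifier on $V^{k+1}$.
\begin{enumerate}
\item[(i)] Every $(k-1)$-cochain $\phi$ with values in an abelian group satisfies $\nu(d\phi\ne0)=(1\pm\eps)\,\pi(d\phi\ne0)$.
\item[(ii)] Every complex valued $(k-1)$-cochain $\phi$ satisfies $\E_\nu|d\phi|^2=(1\pm\eps)\,\E_\pi|d\phi|^2$.
\item[(iii)] If $f_0,\ldots,f_k$ are complex functions on $V^{k+1}$, with $|f_i|\le1$ and $f_i$ independent of $x_i$, then $|\E_\nu\prod_if_i-\E_\pi\prod_if_i|\le\eps$.
\end{enumerate}
If $\nu$ is only $c$-dominant, then in (i) we have $\nu(d\phi\ne0)\ge c\,\pi(d\phi\ne0)$.
\end{proposition}

\begin{proof}
(i) Let $\widehat M$ be the compact dual of the discrete coefficient group $M$, with its Haar probability measure. For each $\chi\in\widehat M$, the function $\chi\circ d\phi$ is a cylinder product. Moreover, $\int|1-\chi(g)|^2d\chi=2$ for every $g\neq0$. Integrating the energy inequality over $\chi$ gives (i), and also the final assertion.

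(ii) Treat the real and imaginary parts separately. For real $\phi$, apply the definition to $\Phi=e^{it\,d\phi}$, divide by $t^2$, and let $t\to0$.

(iii) Each $f_i$ is the average of two unimodular functions that are independent of $x_i$. By multilinearity we may therefore assume that $\Phi=\prod_if_i$ is a cylinder product. For a constant $|\omega|=1$, the energy inequality for $\omega\Phi$ reads
\[
|\re\,\omega(\E_\nu\Phi-\E_\pi\Phi)|\le\eps\,(1-\re\,\omega\E_\pi\Phi).
\]
Choose $\omega$ to make $\omega(\E_\nu\Phi-\E_\pi\Phi)$ real, and choose its sign so that $\re\,\omega\E_\pi\Phi\ge0$.
\end{proof}

\section{Expander Steps and Sparsifiers}\label{s:step}

For a doubly stochastic matrix $P$ on $V$, let $\lambda(P)$ be the norm of $P$ on functions of mean zero. We consider two families of balanced measures.
\begin{itemize}
\item For a probability measure $\alpha$ on $G$, let $\nu_{\alpha,k}$ be the measure on $G^{k+1}$ given by $\nu_{\alpha,k}(x)=n^{-k}\alpha(x_0\cdots x_k)$.
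\item For a doubly stochastic $P$ on $\Z_n$ and $t\in\Z_n$, let $\nu^P_{t,k}$ be the law of the following point $x$. Choose $z\in\Z_n^{k+1}$ uniformly subject to $\sum z_i=t$, and then choose each $x_i$ independently from $P(z_i,\cdot)$.
\end{itemize}

\begin{theorem}\label{t:sp}
Let $\nu$ be either $\nu_{\alpha_1*\cdots*\alpha_k,k}$, where $\lambda(\alpha_i)\le\lambda$ for all $i$, or $\nu^P_{t,k}$, where $\lambda(P)\le\lambda$.
\begin{enumerate}
\item[(i)] If $0<\eps<1$ and $\lambda\le(\eps/36)^{2^{k-1}}$, then $\nu$ is an $\eps$-sparsifier.
\item[(ii)] If $\lambda<1$, then $\nu$ is $c_k(\lambda)$-dominant.
\end{enumerate}
\end{theorem}

We derive this from two inequalities in Hilbert space, which share the following setting. Let $(\nu_z)_{z\in V}$ be probability measures on a finite set $\Omega$, and let $\bar\nu=\E_z\nu_z$. Let $P$ be doubly stochastic on $V$, with $\lambda(P)\le\lambda$. Let $e$ be a unit vector in a Hilbert space, and for each $y\in V$ let $u_y$ be a map from $\Omega$ to the unit sphere of that space.

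We write $\|\cdot\|_z$ and $\langle\cdot,\cdot\rangle_z$ for the norm and inner product of $L^2(\nu_z)$, and $\|\cdot\|$ for the norm of $L^2(\bar\nu)$. Put
\[
\Delta_z(y,y')=\|u_y-u_{y'}\|_z^2,\qquad \Delta(y,y')=\|u_y-u_{y'}\|^2.
\]
The two quantities to be compared are
\[
E=\E_y\|e-u_y\|^2\qquad\text{and}\qquad F=\E_z\sum_yP(z,y)\|e-u_y\|_z^2.
\]
Here $\E_y$ and $\E_z$ are uniform averages over $V$. Define
\[
\bar u=\E_yu_y,\qquad w_z=\sum_yP(z,y)u_y-\bar u,\qquad\sigma^2=\E_y\|u_y-\bar u\|^2,\qquad\tau=\|e-\bar u\|.
\]
The usual variance identities and the definition of $\lambda(P)$ give
\begin{equation}\label{e:var}
E=\tau^2+\sigma^2,\qquad\E_{y,y'}\Delta(y,y')=2\sigma^2,\qquad\E_z\|w_z\|^2\le\lambda^2\sigma^2,
\end{equation}
\begin{equation}\label{e:two}
\E_z\sum_{y,y'}P(z,y)P(z,y')\Delta(y,y')=2\sigma^2-2\E_z\|w_z\|^2.
\end{equation}

\begin{proposition}\label{p:step}
If $\Delta_z(y,y')=(1\pm\delta)\Delta(y,y')$ for all $z,y,y'$, then
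\[
|F-E|\le\big(\sqrt{\lambda^2+4\delta}+4\delta\big)E.
\]
\end{proposition}

\begin{proof}
Since $e$ and the $u_y$ take unit values and $\E_z\nu_z=\bar\nu$,
\[
F=2-2\re\E_z\langle e,\bar u+w_z\rangle_z,\qquad E=2-2\re\E_z\langle e,\bar u\rangle_z.
\]
Therefore
\begin{equation}\label{e:split}
E-F=2\re\E_z\langle\bar u,w_z\rangle_z+2\re\E_z\langle e-\bar u,w_z\rangle_z.
\end{equation}
We estimate both terms through the distances $\Delta_z$, which the hypothesis controls.

Let $b_z(y)=P(z,y)-\frac1n$, so that $w_z=\sum_yb_z(y)u_y$. We have
\[
\sum_yb_z(y)=0,\qquad\E_zb_z(y)=0,\qquad|b_z(y)|\le P(z,y)+\tfrac1n.
\]
Since $\re\langle u_y,u_{y'}\rangle_z=1-\frac12\Delta_z(y,y')$, any real coefficients $a(y)$ satisfy
\begin{equation}\label{e:gram}
\re\Big\langle\sum_ya(y)u_y,\,w_z\Big\rangle_z=-\frac12\sum_{y,y'}a(y)b_z(y')\Delta_z(y,y').
\end{equation}
The same identity holds in $L^2(\bar\nu)$, with $\Delta$ in place of $\Delta_z$.

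First take $a(y)=\frac1n$ in (\ref{e:gram}). If $\Delta_z$ is replaced by $\Delta$, the right side averages to zero over $z$, because $\E_zb_z=0$. Hence, by (\ref{e:var}),
\begin{equation}\label{e:first}
|\re\E_z\langle\bar u,w_z\rangle_z|\le\frac\delta2\,\E_z\sum_{y,y'}\frac1n\Big(P(z,y')+\frac1n\Big)\Delta(y,y')=2\delta\sigma^2.
\end{equation}

Next take $a=b_z$. Comparing the two versions of (\ref{e:gram}) gives
\[
\E_z\|w_z\|_z^2\le\E_z\|w_z\|^2+\frac\delta2\,\E_z\sum_{y,y'}\Big(P(z,y)+\frac1n\Big)\Big(P(z,y')+\frac1n\Big)\Delta(y,y').
\]
The last sum expands into four terms. By (\ref{e:var}) and (\ref{e:two}), each has average at most $2\sigma^2$. Thus $\E_z\|w_z\|_z^2\le(\lambda^2+4\delta)\sigma^2$. Since $\E_z\|e-\bar u\|_z^2=\tau^2$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{e:second}
|\E_z\langle e-\bar u,w_z\rangle_z|\le\tau\sigma\sqrt{\lambda^2+4\delta}.
\end{equation}
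Substitute (\ref{e:first}) and (\ref{e:second}) in (\ref{e:split}), and use $2\tau\sigma\le E$ and $\sigma^2\le E$.
\end{proof}

\begin{proposition}\label{p:weak}
Suppose that $\lambda<1$ and that $c\Delta\le\Delta_z\le C\Delta$ for all $z$, where $0<c\le1\le C$. Then
\[
F\ge\frac{c(1-\lambda^2)}{6C}\,E.
\]
\end{proposition}

\begin{proof}
For two independent samples $y,y'$ from $P(z,\cdot)$, the mean of $\Delta_z(y,y')$ is twice the variance of $u_y$ in $L^2(\nu_z)$. This variance is at most the mean of $\|e-u_y\|_z^2$. Averaging over $z$ and using (\ref{e:var}) and (\ref{e:two}), we obtain
\[
2F\ge\E_z\sum_{y,y'}P(z,y)P(z,y')\Delta_z(y,y')\ge2c(1-\lambda^2)\sigma^2.
\]
On the other hand, let $y\sim P(z,\cdot)$ and let $y'$ be uniform and independent of $(z,y)$. Then
\[
E=\E\|e-u_{y'}\|_z^2\le2\E\|e-u_y\|_z^2+2\E\Delta_z(y,y')\le2F+4C\sigma^2.
\]
Together these give $E\le\big(2+\frac{4C}{c(1-\lambda^2)}\big)F\le\frac{6C}{c(1-\lambda^2)}F$.
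\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sp}]
We first check that both measures have the form
\begin{equation}\label{e:dec}
\nu=\E_z\big(\nu_z\times P(z,\cdot)\big),
\end{equation}
where $\lambda(P)\le\lambda$, each $\nu_z$ is a measure of the same kind on $V^k$ (up to a permutation in one coordinate), and $\E_z\nu_z$ is uniform.

For $\nu^P_{t,k}$, condition on $z_k=z$ and take $\nu_z=\nu^P_{t-z,k-1}$.

For the Cayley measure, let $\alpha'=\alpha_1*\cdots*\alpha_{k-1}$, which is the point mass at the identity when $k=1$. Put
\[
\nu_z(x_0,\ldots,x_{k-1})=n^{-(k-1)}\alpha'(x_0\cdots x_{k-1}z),\qquad P(z,y)=\alpha_k(z^{-1}y).
\]
The definition of convolution gives (\ref{e:dec}), and $\E_z\nu_z$ is uniform. The measure $\nu_z$ is obtained from $\nu_{\alpha',k-1}$ by translating the last coordinate. Decomposing the regular representation shows that $\lambda(P)=\lambda(\alpha_k)$.

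Now let $\Phi=\Phi_0\cdots\Phi_k$ be a cylinder product on $V^{k+1}$. Take $\Omega=V^k$, $e=1$ and $u_y=\Phi(\cdot,y)$. Then $E=\En_\pi(\Phi)$ and $F=\En_\nu(\Phi)$. The factor $\Phi_k$ does not depend on $y$, so
\[
\overline{u_y}\,u_{y'}=\prod_{i=0}^{k-1}\overline{\Phi_i(\cdot,y)}\,\Phi_i(\cdot,y')
\]
is a cylinder product on $V^k$. As $|u_y-u_{y'}|=|1-\overline{u_y}u_{y'}|$, the numbers $\Delta_z(y,y')$ and $\Delta(y,y')$ are its energies with respect to $\nu_z$ and to the uniform measure. This allows us to argue by induction on the dimension.

(i) Let $\eps_j=36(\eps/36)^{2^{k-j}}$ for $0\le j\le k$. Then $\eps_k=\eps$ and $\eps_{j-1}=(\eps_j/6)^2\le\frac1{36}$. Also $\lambda\le\eps_j/2$ for $j\ge1$. We claim that the measures in dimension $j$ are $\eps_j$-sparsifiers. This is trivial for $j=0$. The step from $j-1$ to $j$ follows from Proposition \ref{p:step}, because
\[
\sqrt{\lambda^2+4\eps_{j-1}}+4\eps_{j-1}\le\lambda+3\sqrt{\eps_{j-1}}\le\eps_j.
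\]

(ii) The measures $\nu_z$ on $V^j$ are balanced. By Claim \ref{c:basic}(iii), Proposition \ref{p:weak} applies at the $j$-th step with $C=4^j$. Hence $\nu$ is dominant with constant $\prod_{j=1}^k\frac{1-\lambda^2}{6\cdot4^j}\ge c_k(\lambda)$.
\end{proof}

\section{Proofs of Theorems \ref{t:main}, \ref{t:random} and \ref{t:bounded}}\label{s:proofs}

We begin with a non-abelian supplement in dimension two. Let $K$ be a group, and let $\iota$ map $K$ to the unit sphere of a Hilbert space so that the distance $|\iota(g)-\iota(g')|$ is invariant under left and right multiplication. One example is $\iota(g)=\delta_g\in\ell^2(K)$. Another is a unitary group with the normalized Hilbert--Schmidt norm, which includes permutation groups with the Hamming distance.

\begin{proposition}\label{p:nonab}
Let $\nu=\nu_{\alpha_1*\alpha_2,2}$, where $\lambda(\alpha_i)\le\lambda=(\eps/36)^2$ and $0<\eps<1$. For $f_{01},f_{12},f_{20}:G^2\to K$ put $\Phi(x)=f_{01}(x_0,x_1)f_{12}(x_1,x_2)f_{20}(x_2,x_0)$. Then
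\[
\E_\nu|\iota(\Phi)-\iota(1)|^2=(1\pm\eps)\,\E_\pi|\iota(\Phi)-\iota(1)|^2.
\]
\end{proposition}

\begin{proof}
Use the decomposition (\ref{e:dec}), with $e=\iota(1)$ and $u_y=\iota(\Phi(\cdot,y))$. By invariance, $|u_y-u_{y'}|=|R(x_0)-R'(x_1)|$, where
\[
R(x_0)=\iota\big(f_{20}(y',x_0)f_{20}(y,x_0)^{-1}\big),\qquad R'(x_1)=\iota\big(f_{12}(x_1,y')^{-1}f_{12}(x_1,y)\big).
\]
Let $s^2$ and $s'^2$ be the variances of $R$ and $R'$, so that $\Delta(y,y')\ge s^2+s'^2$. The measure $\nu_z$ has uniform marginals, and its transition matrix has second singular value $\lambda(\alpha_1)$. Hence
\[
|\Delta_z(y,y')-\Delta(y,y')|\le2\lambda ss'\le\lambda\Delta(y,y').
\]
Proposition \ref{p:step} with $\delta=\lambda$ bounds the relative error by $5\lambda+2\sqrt\lambda\le\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\alpha_i$ be uniform on $A_i$. Since the $m$ products are distinct, $\alpha=\alpha_1*\cdots*\alpha_k$ is uniform on $A$. So $\nu=\nu_{\alpha,k}$ is uniform on the $mn^k$ top simplices of $Y_{A,k}$. By Theorem \ref{t:sp}(i), it is an $\eps$-sparsifier.

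(i) The first assertion is Proposition \ref{p:cons}(i). The complexes $Y_{A,k}$ and $Y_{G,k}$ have the same $(k-1)$-skeleton, so $\|[\phi]\|$ is the same in both. Now apply Claim \ref{c:basic}(i).

(ii) Apply Proposition \ref{p:cons}(iii), with $f_i(x)$ the indicator that the $i$-th facet of $x$ lies in $\mathcal F$.

(iii) By (\ref{e:alt}), $\|d\tilde\phi\|_{Y_{A,k}}=(k+1)!\,\|d\phi\|_{X_{A,k}}$, and likewise for the complete complexes. The first two assertions thus follow from (i) and Claim \ref{c:basic}(ii). In the same way, Proposition \ref{p:cons}(ii) gives
\[
\sum_{\sigma\in X_{A,k}}|d\phi(\sigma)|^2\ge(1-\eps)\frac mn\sum_{\sigma\in\dn}|d\phi(\sigma)|^2
\]
for complex $\phi$. For $\phi\in\ker d_{k-2}^*$, the sum on the right equals $n\sum_\tau|\phi(\tau)|^2$. Moreover, $\mu_{k-1}(X_{A,k})$ is the minimum of the left side over unit vectors in $\ker d_{k-2}^*$. Both facts are in \cite[Claim 2.1, Proposition 2.2]{BM}, and the bound on $\mu_{k-1}$ follows.

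(iv) Let $K=\pi_1(Y_{A,2})$ and $\iota(g)=\delta_g$. Fix a spanning tree, and label each oriented edge by the element of $K$ that it represents. The product of the labels around every triangle of $Y_{A,2}$ is $1$. By Proposition \ref{p:nonab}, the same holds for every triangle of $Y_{G,2}$. So the identity map of $K$ factors through $\pi_1(Y_{G,2})$, which is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:random}]
(i) The matrix Bernstein inequality \cite[Theorem 1.6]{T} implies the following. If $Z_1,\ldots,Z_r$ are independent random unitary $d\times d$ matrices of mean zero, then
\[
\Pr\Big[\Big\|\sum_jZ_j\Big\|\ge\lambda r\Big]\le2d\exp\Big(-\frac{\lambda^2r}{2+2\lambda/3}\Big).
\]
For our choice of $r$, this is at most $2d/n^2$. Apply it to each nontrivial irreducible representation. The dimensions sum to at most $n$, so $\Pr[\lambda(A_i)>\lambda]\le2/n$.

Now consider two different index tuples in $\{1,\ldots,r\}^k$. Some sampled element occurs exactly once in the first product and does not occur in the second. So the two products agree with probability $1/n$. A union bound completes the proof.

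(ii) Suppose that $|A|<\sum_{i\le k}\binom\ell i$. By counting dimensions, some nonzero polynomial function $q:\F_2^\ell\to\F_2$ of degree at most $k$ vanishes on $A$. Every monomial of $q(x_0+\cdots+x_k)$ omits one of the $k+1$ blocks $x_i$. Hence $q(x_0+\cdots+x_k)=d\phi(x)$ for some cochain $\phi$. Then $\|d\phi\|_{Y_{A,k}}=0$, while $\phi$ is not a coboundary, because $d\phi\ne0$ on $Y_{G,k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bounded}]
A balanced measure gives each point mass at most $n^{-k}$.

(i) Let $P$ be the normalized adjacency matrix of $\Gamma$, and let $\nu=\nu^P_{0,k}$. The tuples with distinct entries in the support of $\nu$ are the orderings of the $k$-simplices of $X_{\Gamma,k}$. By (\ref{e:alt}), Theorem \ref{t:sp}(ii) and Proposition \ref{p:cons},
\[
\frac{(k+1)!}{n^k}\|d\phi\|_{X_{\Gamma,k}}\ge\nu(d\tilde\phi\ne0)\ge c_k(\lambda)\,\pi(d\tilde\phi\ne0)=c_k(\lambda)\frac{(k+1)!}{n^{k+1}}\|d\phi\|_{\dn}.
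\]
Now apply Claim \ref{c:basic}(ii).

(ii) Let $\alpha$ be the $k$-th convolution power of the uniform measure on $S$. The same argument for $\nu_{\alpha,k}$ gives $\|d\phi\|_{Y_{S^k,k}}\ge c_k(\lambda)\|d\phi\|_{Y_{G,k}}/n$, and Claim \ref{c:basic}(i) applies.

(iii) By \cite{LPS}, the generating set $S$ is symmetric of size $p+1$ and satisfies $\lambda(S)\le2\sqrt p/(p+1)$. Its Cayley graph has girth at least $2\log_pq>2k$. So the reduced words of length $k$ represent distinct elements, and $|A|=(p+1)p^{k-1}$.

Let $\alpha$ be as in (ii), and let $\beta$ be uniform on $A$. A random word of length $k$ is reduced with probability at least $1-k/p$, so $\sum_a|\alpha(a)-\beta(a)|\le2k/p$. The energy $\En_{\nu_{\alpha,k}}(\Phi)$ is linear in $\alpha$. Applying Claim \ref{c:basic}(iii) to the balanced measures $\nu_{\delta_a,k}$, we get
\[
|\En_{\nu_{\alpha,k}}(\Phi)-\En_{\nu_{\beta,k}}(\Phi)|\le\frac{2k}p\,4^{k+1}\En_\pi(\Phi).
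\]
For large $p$, Theorem \ref{t:sp}(i) shows that $\nu_{\alpha,k}$ is an $\frac\eps2$-sparsifier. Therefore $\nu_{\beta,k}$ is an $\eps$-sparsifier when $p\ge p_0(k,\eps)$. This is all that was used in parts (i) and (ii) of Theorem \ref{t:main}.
\end{proof}

\noindent{\bf Remark:} If $\lambda(\Gamma)\le(\eps/36)^{2^{k-1}}$, then $\nu^P_{0,k}$ is an $\eps$-sparsifier supported on at most $D^{k+1}n^k$ points. Thus $X_{\Gamma,k}$, with the weights given by this measure, approximates every coboundary of $\dn$ within $1\pm\eps$. By Proposition \ref{p:cons}(iii), the measure also fools all cylinder intersections of multiparty communication complexity \cite{BNS}, with error $\eps$. Any measure with that property has at least $(1-\eps)n^k$ points in its support, as one sees by projecting to $k$ coordinates.

\section{Proof of Theorem \ref{t:ap}}\label{s:ap}

In this section $G$ is abelian. We first prove a version for bounded functions that covers more general patterns.

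\begin{proposition}\label{p:comm}
Let $0<\delta<1$ and $\alpha=\alpha_1*\cdots*\alpha_k$, where $\lambda(\alpha_i)\le(\delta/36)^{2^{k-1}}$. Let $T_0,\ldots,T_k$ be commuting measure preserving actions of $G$ on a probability space, and let $|f_i|\le1$. Then the function $I(a)=\int\prod_{i=0}^kf_i(T_i^a\omega)\,d\omega$ satisfies
\[
|\E_{a\sim\alpha}I(a)-\E_{a\in G}I(a)|\le\delta.
\]
\end{proposition}

\begin{proof}
For $x\in G^{k+1}$ write $s=x_0+\cdots+x_k$, and put
\[
F_i^\omega(x)=f_i\big(T_i^{s}\,T_0^{-x_0}\cdots T_k^{-x_k}\omega\big).
\]
The total exponent of $T_i$ is $s-x_i$, so $F_i^\omega$ does not depend on $x_i$. Since the actions preserve the measure, $\int\prod_iF_i^\omega(x)\,d\omega=I(s)$. The sum $s$ has law $\alpha$ under $\nu_{\alpha,k}$, and is uniform under $\pi$. Apply Theorem \ref{t:sp}(i) and Proposition \ref{p:cons}(iii) for each $\omega$, and integrate.
\end{proof}

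For example, let the space be $G^k$, let $T_0$ be trivial, and let $T_i$ translate the $i$-th coordinate. Then $O(\log^k|G|)$ side lengths suffice to approximate the density of $k$-dimensional corners in every subset of $G^k$ simultaneously.

\begin{proof}[Proof of Theorem \ref{t:ap}]
For a probability measure $\beta$ on $G$ put $\Lambda_\beta(f_0,\ldots,f_k)=\E_{a\sim\beta}\E_x\prod_if_i(x+ia)$. Let $\alpha$ be the uniform measure on the multiset $B$, and let $\alpha_0$ be uniform on $G$. Both satisfy $\lambda(\cdot)\le\lambda$. Normalize so that $\|f_i\|_{k+1}=1$. For a threshold $L>0$, write $f_i=f_i'+f_i''$, where $f_i'=f_i\cdot1_{\{|f_i|\le L\}}$.

Let $\beta\in\{\alpha,\alpha_0\}$. The difference $\Lambda_\beta(f_0,\ldots,f_k)-\Lambda_\beta(f_0',\ldots,f_k')$ telescopes into $k+1$ terms. The $i$-th term has $f_i''$ in position $i$, and $f_j$ or $f_j'$ in each position $j\ne i$. Choose a position $j$ with $|j-i|=1$, and set
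\[
g=|f_i''|^{(k+1)/2},\qquad g'=|f_j|^{(k+1)/2}.
\]
Then $\|g\|_2,\|g'\|_2\le1$ and $\E g\le L^{-(k+1)/2}$. Since $j-i=\pm1$, Fourier expansion gives
\[
\E_{a\sim\beta}\E_x\,g(x+ia)g'(x+ja)\le\E g\cdot\E g'+\lambda\le L^{-(k+1)/2}+\lambda.
\]
Apply H\"older's inequality, with exponent $\frac{k+1}2$ for the pair of positions $i,j$ and exponent $k+1$ for each of the other $k-1$ positions. It bounds the $i$-th term by
\[
\big(L^{-(k+1)/2}+\lambda\big)^{2/(k+1)}\le L^{-1}+\lambda^{2/(k+1)}.
\]

The functions $f_i'/L$ are bounded by $1$. So Proposition \ref{p:comm} applies to them, with $T_i^a$ the translation by $ia$, provided that $\lambda\le(\delta/36)^{2^{k-1}}$. Altogether,
\[
|\Lambda_\alpha(f_0,\ldots,f_k)-\Lambda_{\alpha_0}(f_0,\ldots,f_k)|\le2(k+1)\big(L^{-1}+\lambda^{2/(k+1)}\big)+L^{k+1}\delta.
\]
Choose $L$ large, then $\delta$ small, then $\lambda$ small, to make this at most $\eps$. Multisets $A_i$ with $\lambda(A_i)\le\lambda$ and size $O(\lambda^{-2}\log|G|)$ exist by the proof of Theorem \ref{t:random}(i).
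\end{proof}

\section{Concluding Remarks}\label{s:con}

We have seen that one expander step per dimension suffices for a Cayley complex to imitate the complete complex in its coboundaries and in its mixing. Several questions are left open by this approach.

\begin{itemize}
\item Our generating sets are products. Do conclusions (i) and (ii) of Theorem \ref{t:main} hold, over every group, for $O(\log^kn)$ \emph{independent} random elements? Do the generators of \cite{LPS} themselves give coboundary expanders?

Conclusion (iv) does fail for independent elements. A random $A\subset\Z_p$ with $3\le|A|=o(p^{1/4})$ is asymptotically almost surely a Sidon set, and then all vertex links of $Y_{A,2}$ have girth at least $6$. The complex is therefore nonpositively curved, hence aspherical. Its Euler characteristic exceeds $1$, so it is not simply connected.

\item The bound $\log^kn$ is optimal for $\F_2^\ell$, but the obstruction comes from the large rank of this group. Can the mixing property of Theorem \ref{t:main}(ii) be achieved over $\Z_p$ with $|A|=O(\log p)$?

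\item Each step of Proposition \ref{p:step} takes a square root of the error, as in \cite{V}. The degree needed for a factor $1\pm\eps$ is thus doubly exponential in $k$, while Theorem \ref{t:bounded}(i) needs only an exponential degree to give some positive expansion. It would be good to know whether an exponential degree suffices for the sharp estimate as well.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{AR} N. Alon and Y. Roichman, Random Cayley graphs and expanders, \emph{Random Structures Algorithms} 5 (1994), 271--284.
\bibitem{BNS} L. Babai, N. Nisan and M. Szegedy, Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs, \emph{J. Comput. System Sci.} 45 (1992), 204--232.
\bibitem{BM} O. Beit-Aharon and R. Meshulam, Spectral expansion of random sum complexes, \emph{J. Topol. Anal.} 12 (2020), 989--1002; arXiv:1801.06466.
\bibitem{BV} A. Bogdanov and E. Viola, Pseudorandom bits for polynomials, \emph{SIAM J. Comput.} 39 (2010), 2464--2486.
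\bibitem{BC} J. Bri\"et and D. Castro-Silva, On the threshold for Szemer\'edi's theorem with random differences, arXiv:2304.03234.
\bibitem{BR} J. Bri\"et and S. Rao, Arithmetic expanders and deviation bounds for random tensors, arXiv:1610.03428.
\bibitem{CL} M. Chapman and A. Lubotzky, Stability of homomorphisms, coverings and cocycles II: examples, applications and open problems, arXiv:2311.06706.
\bibitem{D} G. Dahia, Szemer\'edi's theorem with random differences and arithmetic Kakeya, arXiv:2610.18859.
\bibitem{DK} D. Dotterrer and M. Kahle, Coboundary expanders, \emph{J. Topol. Anal.} 4 (2012), 499--514.
\bibitem{G} M. Gromov, Singularities, expanders and topology of maps. Part 2, \emph{Geom. Funct. Anal.} 20 (2010), 416--526.
\bibitem{JM} A. Jalan and D. Moshkovitz, Near-optimal Cayley expanders for abelian groups, \emph{Proc. FSTTCS} 2021.
\bibitem{LMR} N. Linial, R. Meshulam and M. Rosenthal, Sum complexes---a new family of hypertrees, \emph{Discrete Comput. Geom.} 44 (2010), 622--636.
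\bibitem{L} S. Lovett, Unconditional pseudorandom generators for low degree polynomials, \emph{Theory Comput.} 5 (2009), 69--82.
\bibitem{LLR} A. Lubotzky, Z. Luria and R. Rosenthal, Random Steiner systems and bounded degree coboundary expanders of every dimension, arXiv:1512.08331.
\bibitem{LM} A. Lubotzky and R. Meshulam, Random Latin squares and 2-dimensional expanders, \emph{Adv. Math.} 272 (2015), 743--760.
\bibitem{LPS} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs, \emph{Combinatorica} 8 (1988), 261--277.
\bibitem{M} R. Meshulam, Random balanced Cayley complexes, arXiv:2211.02085.
\bibitem{MW} R. Meshulam and N. Wallach, Homological connectivity of random $k$-dimensional complexes, \emph{Random Structures Algorithms} 34 (2009), 408--417.
\bibitem{O} OpenAI, Bounded-degree coboundary expanders in every dimension, preprint, September 2026, github.com/openai/math.
\bibitem{T} J. Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012), 389--434.
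\bibitem{V} E. Viola, The sum of $d$ small-bias generators fools polynomials of degree $d$, \emph{Comput. Complexity} 18 (2009), 209--217.
\end{thebibliography}

\end{document}
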